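\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem*{lesigne}{Lesigne's Theorem}
\newtheorem*{abelian}{The Abelian Radon Transform Theorem}
\newtheorem*{weyl}{Weyl's Inequality}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\operatorname{e}}

\begin{document}

\title[Wiener--Wintner with nilpotent weights]{Wiener--Wintner for the Hilbert Transform with Nilpotent Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a noncommutative Wiener--Wintner theorem for the Hilbert transform. Let $(X,\mu,T)$ be an invertible measure preserving system and $f\in L^p(X)$, $p>1$. Outside a single null set, the series
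\[
\lim_{N\to\infty}\sum_{0<|n|\le N}\frac{f(T^nx)}{n}\,U_1^{P_1(n)}\cdots U_k^{P_k(n)}
\]
converges strongly, for all integer polynomials $P_i$ and all unitary operators $U_i$ which generate a nilpotent group. The proof also shows that discrete singular Radon transforms along polynomial sequences in nilpotent groups of arbitrary step are bounded on $\ell^2$. Ionescu, Magyar and Wainger had proved this in step two.
\end{abstract}

\maketitle

\section{The Main Theorem}

Lacey and Terwilleger \cite{LT} showed that the ergodic Hilbert transform converges almost everywhere simultaneously for all modulations $\e(\theta n)$, where $\e(u)=e^{2\pi iu}$. By the spectral theorem, this amounts to inserting the powers $U^n$ of an arbitrary unitary operator in the series. Our subject is what happens when one inserts several operators, which need not commute.

A \emph{nilpotent weight} of step $s$ and degree $d$ is a sequence
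\begin{equation}\label{e.U}
U(n)=U_1^{P_1(n)}\cdots U_k^{P_k(n)},\qquad n\in\Z .
\end{equation}
Here the $U_i$ are unitary operators on a Hilbert space which generate a nilpotent group of step at most $s$, and the $P_i$ are integer valued polynomials of degree at most $d$. The number $k$ and the Hilbert space are arbitrary. Write $\mathcal U_{s,d}$ for the class of these weights, and for a function $f$ on $\Z$ set
\[
\mathcal C_{s,d}f(x)=\sup_{U\in\mathcal U_{s,d}}\ \sup_{N}\Bigl\|\sum_{0<|n|\le N}\frac{f(x+n)}{n}\,U(n)\Bigr\| ,
\]
the norm being the operator norm. For $s=d=1$ this is Carleson's operator on the integers.

\begin{theorem}\label{t.main}
For all $s,d\ge1$ and $1<p<\infty$,
\[
\|\mathcal C_{s,d}f\|_{\ell^p(\Z)}\le C_{s,d,p}\|f\|_{\ell^p(\Z)} .
\]
\end{theorem}

\begin{corollary}\label{c.ww}
Let $(X,\mu,T)$ be an invertible probability preserving system, and let $f\in L^p(X)$ with $p>1$. There is a set $X_f$ of full measure such that, for every $x\in X_f$ and every nilpotent weight $U$, the limit
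\[
\lim_{N\to\infty}\sum_{0<|n|\le N}\frac{f(T^nx)}{n}\,U(n)
\]
exists in the strong operator topology.
\end{corollary}

In particular, let $x\in X_f$, let $S_1,\dots,S_k$ be measure preserving transformations of another space $Y$ which generate a nilpotent group, and let $h\in L^2(Y)$. Then the symmetric partial sums of
\[
\sum_{n\ne0}n^{-1}f(T^nx)\,h\bigl(S_1^{P_1(n)}\cdots S_k^{P_k(n)}y\bigr)
\]
converge in $L^2(Y)$.

The case of constant $f$ already answers an open question. In that case we can treat every Calder\'on--Zygmund kernel, by which we mean a function $K\in C^1(\R\setminus\{0\})$ such that
\[
|uK(u)|+|u^2K'(u)|\le1,\qquad \Bigl|\int_{a<|u|<b}K(u)\,du\Bigr|\le1\quad(0<a<b).
\]

\begin{theorem}\label{t.radon}
For all such $K$, all $U\in\mathcal U_{s,d}$ and all $N$,
\[
\Bigl\|\sum_{0<|n|\le N}K(n)U(n)\Bigr\|\le C_{s,d}.
\]
In particular, let $A(n)=a_1^{P_1(n)}\cdots a_k^{P_k(n)}$ be a polynomial sequence in a discrete nilpotent group $G$ of any step. Then the singular Radon transforms
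\[
h\longmapsto\sum_{0<|n|\le N}K(n)\,h(A(n)^{-1}\,\cdot\,)
\]
are bounded on $\ell^2(G)$, with a bound that depends only on the step of $G$ and the degrees of the $P_i$.
\end{theorem}

Two classical results stand behind these statements, and we shall use both. The first is from \cite{Les}; see also \cite{HK}. The second is due to Arkhipov and Oskolkov \cite{AO} for $K(u)=1/u$, and to Stein and Wainger \cite{SW} in general. As stated, it follows from \cite[Theorem 1.1]{IW}, applied on $\ell^2$ to the moment curve and to smooth truncations of $K$.

\begin{lesigne}
If $f\in L^\infty(X)$, then for almost every $x$ the averages $N^{-1}\sum_{n=1}^N\e(P(n))f(T^nx)$ converge for all real polynomials $P$.
\end{lesigne}

\begin{abelian}
The sums $\sum_{M<|n|\le N}K(n)\e(P(n))$ are bounded uniformly in $M,N$, in the Calder\'on--Zygmund kernel $K$, and in the real polynomial $P$ of a given degree.
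\end{abelian}

For linear phases, the oscillation inequality of \cite{LT} was sharpened to a variational one in \cite{OSTTW}. A return times theorem for the Hilbert series is in \cite{DLTT}, and a version along the primes is in \cite{FKMS}. Lacey \cite{La} asked for a Hilbert transform form of Lesigne's Theorem. In continuous time, the maximal inequality for scalar polynomial phases is due to Lie \cite{Lie} and Zorin-Kranich \cite{ZK}, and convergence to Becker, Jamneshan and Thiele \cite{BJT}. On the integers, phases without a linear term are treated by Krause and Roos \cite{KR} and by Krause \cite{Kr}.

Averages along nilpotent weights converge strongly by a theorem of Bergelson and Leibman \cite{BL}. Singular sums have been harder. Ionescu, Magyar, Stein and Wainger \cite{IMSW} treated certain Radon transforms in step two. Ionescu, Magyar and Wainger \cite{IMW} then proved the $\ell^2$ bound for all polynomial sequences in step two, and left the higher steps open. The nilpotent circle method of Ionescu, Magyar, Mirek and Szarek \cite{IMMS} is likewise confined to step two. As far as we know, Theorem~\ref{t.radon} is new in every step $s\ge3$, even for $K(u)=1/u$, and Theorem~\ref{t.main} is new for every $s\ge2$.

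The main point of the paper is a comparison principle, Proposition~\ref{p.compare}. It says that, against an \emph{arbitrary} kernel, nilpotent weights are no worse than scalar polynomial phases on arithmetic progressions. The proof is an induction on the step. At scales where the central character is far from rational, the Cauchy--Schwarz inequality gives decay. At the remaining scales we change the representation, by taking a tensor product with one that has an almost invariant vector. This makes the central character exactly rational, and the step then drops at the cost of a periodic matrix factor. The passage to nearby rational characters is in the spirit of the continuity arguments for rotation algebras, as in \cite{CEY}.

We also need a scalar Carleson theorem on progressions, Proposition~\ref{p.scalar}, and we include a proof. It follows Carleson's scheme \cite{Car} of sorting frequencies by the size of their coefficients. It also uses the separation of trees from \cite{Fef,Lie} and Petermichl's averaging \cite{Pe}. Theorem~\ref{t.radon} does not depend on it.

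\section{Deduction of the Main Results}

Fix $s$ and $d$, put $D=sd$, and fix an exponent $1<t\le2$. Implied constants may depend on these parameters. From now on, $P$ denotes a real polynomial of degree at most $D$. For a sequence $c$ and $M\ge1$, write
\[
\|c\|_M=\Bigl(M^{-1}\sum_{|n|\le M}|c(n)|^t\Bigr)^{1/t}.
\]
For a kernel $w:\Z\to\mathbb C$ with $w(0)=0$, and for integers $Q\ge1$, define
\begin{align*}
\mathfrak m(w)&=\sup_{M\ge1}\|n\,w(n)\|_M,\\
\mathfrak c_Q(w)&=\sup_{P}\sup_{Q\le M<N}\Bigl(\frac1Q\sum_{r\bmod Q}\Bigl|Q\sum_{\substack{M<|n|\le N\\ n\equiv r\ (Q)}}w(n)\e(P(n))\Bigr|^t\Bigr)^{1/t},\\
\mathfrak B_b(w)&=\mathfrak m(w)+\sup_{Q\ge1}Q^{-b}\,\mathfrak c_Q(w).
\end{align*}

\begin{proposition}\label{p.compare}
There is $b=b(s,d,t)>0$ such that, for all kernels $w$, all $U\in\mathcal U_{s,d}$ and all $N$,
\[
\Bigl\|\sum_{|n|\le N}w(n)U(n)\Bigr\|\lesssim\mathfrak B_b(w).
\]
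Suppose that $\mathfrak B_b(w)<\infty$, and that $\sum_{|n|\le N}w(n)\e(P(n))$ converges as $N\to\infty$ for every $P$. Then $\sum_{|n|\le N}w(n)U(n)$ converges strongly for every $U\in\mathcal U_{s,d}$.
\end{proposition}

In the next statement, $\varphi$ is a particular even function supported in $[-1,1]$, with $\varphi(0)=1$ and $\varphi'$ Lipschitz. It is defined in \eqref{e.phi}. The $3$-variation of a sequence is
\[
V^3(a_j)=\sup_{j_0<j_1<\cdots}\Bigl(\sum_i|a_{j_{i+1}}-a_{j_i}|^3\Bigr)^{1/3}.
\]

\begin{proposition}\label{p.scalar}
For $f:\Z\to\mathbb C$, put $w_x(n)=f(x+n)/n$ for $n\ne0$. If $b>0$ and $t<p<\infty$, then
\begin{equation}\label{e.max}
\|\mathfrak B_b(w_x)\|_{\ell^p(x)}\lesssim_{b,p}\|f\|_p .
\end{equation}
If $m$ is large enough and $|f|\le\mathbf 1_E$, then
\begin{equation}\label{e.var}
\Bigl\|\sup_PV^3\Bigl(\sum_n\varphi(2^{-j}n)w_x(n)\e(P(n)):j\ge0\Bigr)\Bigr\|_{\ell^m(x)}\lesssim_m|E|^{1/m}.
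\end{equation}
\end{proposition}

Theorem~\ref{t.main} is immediate from the two propositions, with any $t<p$.

\begin{proof}[Proof of Theorem~\ref{t.radon}]
Take $w=K$. Then $\mathfrak m(K)\lesssim1$. For $0\le r<Q$ and $|l|\ge2$ we have $|QK(r+Ql)-QK(Ql)|\lesssim l^{-2}$, and $QK(Q\,\cdot)$ is again a Calder\'on--Zygmund kernel. Replacing the condition $M<|r+Ql|\le N$ by $M<|Ql|\le N$ affects $O(1)$ terms, each of size $O(1)$. The Abelian Radon Transform Theorem therefore gives $\mathfrak c_Q(K)\lesssim1$, uniformly in $Q$. Now apply Proposition~\ref{p.compare}. The last assertion is the case of the regular representation of $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.ww}]
It is enough to treat one pair $(s,d)$, and we may assume $p<\infty$. Choose $t<p$. By Calder\'on's transference principle \cite{Cal}, the inequality \eqref{e.max} holds on $X$ for $w_x(n)=f(T^nx)/n$. So $\mathfrak B_b(w_x)<\infty$ almost everywhere. By Proposition~\ref{p.compare}, it remains to show that for almost every $x$ the scalar series converges for all $P$. The maximal inequality lets us assume that $f$ is bounded.

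Put $c(n)=f(T^nx)\e(P(n))$. For almost every $x$, the following two facts hold for all $P$. First, by the transferred form of \eqref{e.var}, the sums
\[
\Sigma_j=\sum_{n\ne0}\varphi(2^{-j}n)\,c(n)/n
\]
converge as $j\to\infty$. Second, by Lesigne's Theorem for $T$ and $T^{-1}$, the sequence $c$ has Ces\`aro limits $L_\pm$ at $\pm\infty$. Summation by parts then gives
\[
2^{-j}\sum_n\psi(2^{-j}n)c(n)=(L_+-L_-)\int_0^\infty\psi+o(1),
\]
uniformly over odd functions $\psi$ supported in $[-2,2]$ whose total variation is bounded by a fixed constant.

The choice $\psi(u)=(\varphi(u/2)-\varphi(u))/u$ gives $\Sigma_{j+1}-\Sigma_j\to(L_+-L_-)\log2$, so that $L_+=L_-$. For $2^{j-1}<N\le2^j$, the choice $\psi(u)=(\mathbf 1_{|u|\le2^{-j}N}-\varphi(u))/u$ now gives $\sum_{0<|n|\le N}c(n)/n-\Sigma_j\to0$.
\end{proof}

\section{Main Lemmas}

Let $\Gamma$ be the free nilpotent group of step $s$ on generators $y_1,\dots,y_D$. Let $\Gamma=\Gamma_1\supset\Gamma_2\supset\cdots$ be its lower central series, and put
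\[
g(n)=y_1^{\binom n1}y_2^{\binom n2}\cdots y_D^{\binom nD}.
\]
Every $U\in\mathcal U_{s,d}$ has the form
\[
U(n)=U(0)\,\pi(g(n))
\]
for a unitary representation $\pi$ of $\Gamma$. Indeed, filter the group generated by the $U_i$ by taking as $j$th subgroup the term of index $\lceil j/d\rceil$ in its lower central series. The sequence \eqref{e.U} is polynomial for this filtration, so it has a Taylor expansion of the stated form \cite[Appendix A]{GT1}. All representations below are unitary. Since $\Gamma$ is countable, we may assume that they act on separable spaces.

The group $L_\ell=\Gamma_\ell/\Gamma_{\ell+1}$ is the degree $\ell$ part of the free Lie ring on $y_1,\dots,y_D$. It is spanned by the brackets
\[
y_J=[\cdots[y_{j_1},y_{j_2}],\dots,y_{j_\ell}],
\]
and it is graded by the \emph{weight} $|J|=j_1+\dots+j_\ell$. Fix a basis of $L_\ell$ consisting of homogeneous elements $\beta$, with weights $|\beta|$.

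We say that $\pi$ has \emph{step $\ell$} if it is trivial on $\Gamma_{\ell+1}$. We say that it has \emph{central character} $\theta\in\operatorname{Hom}(L_\ell,\R/\Z)$ if, in addition, each $z\in\Gamma_\ell$ acts by the scalar $\e(\theta(z))$. By the spectral theorem, a representation of step $\ell$ is a direct integral of representations with central characters.

The \emph{height} of $\theta$ at scale $M\ge1$ is
\[
H_M(\theta)=\min_{q\ge1}\ \max\Bigl(q,\ \max_\beta M^{|\beta|}\|q\theta(\beta)\|_{\R/\Z}\Bigr).
\]
It is nondecreasing in $M$. If $\theta$ has infinite order, the height tends to infinity. If $\theta$ has order $q$, then
\begin{equation}\label{e.order}
H_M(\theta)=q\qquad\text{for }M\ge q^2 .
\end{equation}
Indeed, if $q'<q$, then $\|q'\theta(\beta)\|_{\R/\Z}\ge1/q$ for some $\beta$.

We use the following standard estimate; see \cite[\S8]{GT2} or \cite[\S3 and Appendix]{Kr}. The constant $C$ depends only on the degree and the number of variables.

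\begin{weyl}
Let $\sum_I\alpha_In^I$ be a real polynomial in several variables. Suppose that the average of $\e(\sum_I\alpha_In^I)$ over the integer points of a cube containing the origin, of side comparable to $M\ge1$, has modulus at least $\delta\in(0,\frac12]$. Then there is an integer $1\le q\le\delta^{-C}$ such that $\|q\alpha_I\|_{\R/\Z}\le\delta^{-C}M^{-|I|}$ for all $I\ne0$.
\end{weyl}

The first lemma says that a large height forces cancellation, whatever the coefficients are.

\begin{lemma}\label{l.decay}
There is $\kappa>0$ with the following property. If $\ell\ge2$ and $\pi$ has central character $\theta$ on $L_\ell$, then for all $M\ge1$ and all sequences $c$,
\[
\Bigl\|M^{-1}\sum_{|n|\le M}c(n)\pi(g(n))\Bigr\|\lesssim H_M(\theta)^{-\kappa}\|c\|_M .
\]
\end{lemma}

\begin{proof}
Suppose first that $|c|\le1$. Let $\E$ denote an average over integers in $[-M,M]$, and let $A=\E_n\,c(n)\pi(g(n))$. The alternating product $AA^*A\cdots$ of $\ell$ factors has norm $\|A\|^\ell$. Write it as $A_1\cdots A_\ell$, where
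\[
A_i=\E_{n_i}c_i(n_i)\pi(u_i),\qquad u_i=g(n_i)^{\pm1},\qquad |c_i|\le1 .
\]
Let $u_i'$ be the same element formed with an independent variable $n_i'$. Put $z_i=u_{i+1}\cdots u_\ell$, and for $\omega\in\Gamma$ set
\[
\Phi_i(\omega)=\bigl\|\E_{n_{i+1},\dots,n_\ell}\,\pi(z_i^{-1}\omega z_i)\bigr\| .
\]
Define recursively
\[
\omega_1=(u_1')^{-1}u_1,\qquad
\omega_{i+1}=\bigl((u_{i+1}')^{-1}\omega_iu_{i+1}'\bigr)^{-1}\bigl(u_{i+1}^{-1}\omega_iu_{i+1}\bigr).
\]
For a unit vector $v$, the Cauchy--Schwarz inequality gives
\[
\|A_1\cdots A_\ell v\|^2\le\E_{n_2,\dots,n_\ell}\|A_1\pi(z_1)v\|^2\le\E_{n_1,n_1'}\Phi_1(\omega_1).
\]
Since $z_i=u_{i+1}z_{i+1}$, the same argument gives
\begin{align*}
\bigl\|\E\,\pi(z_i^{-1}\omega_iz_i)v\bigr\|^2
&\le\E_{n_{i+2},\dots,n_\ell}\bigl\|\E_{n_{i+1}}\pi(u_{i+1}^{-1}\omega_iu_{i+1})\pi(z_{i+1})v\bigr\|^2\\
&=\E_{n_{i+1},n_{i+1}'}\bigl\langle\E_{n_{i+2},\dots,n_\ell}\pi(z_{i+1}^{-1}\omega_{i+1}z_{i+1})v,v\bigr\rangle .
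\end{align*}
Thus $\Phi_i(\omega_i)^2\le\E\,\Phi_{i+1}(\omega_{i+1})$ for $i<\ell-1$. By induction $\omega_i\in\Gamma_i$, so for $i=\ell-1$ the last inner product is the scalar $\e(\theta(\omega_\ell))$. Altogether,
\begin{equation}\label{e.cs}
\|A\|^{\ell2^\ell}\le\E_{n,n'}\,\e(\theta(\omega_\ell)).
\end{equation}

In $L_1$, put $\Delta_i=\sum_j\bigl(\binom{n_i}j-\binom{n_i'}j\bigr)y_j$. Brackets are multilinear, so the class of $\omega_\ell$ in $L_\ell$ is $\pm[\cdots[\Delta_1,\Delta_2],\dots,\Delta_\ell]$. Choose real representatives for the numbers $\theta(y_J)$. For fixed $n'$, the phase in \eqref{e.cs} is then
\[
\pm\sum_J\theta(y_J)\prod_{i=1}^\ell\binom{n_i}{j_i}
\]
plus terms that each omit one of the variables $n_i$. Write the displayed sum as $\pm\sum_I\alpha_In^I$. Each of its monomials contains all $\ell$ variables, so the $\alpha_I$ are, up to sign, coefficients of the full phase.

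Suppose that $\|A\|\ge\delta$, where $\delta\le\frac12$. For some $n'$, the average over $n$ in \eqref{e.cs} has modulus at least $\delta^{\ell2^\ell}$. Weyl's Inequality supplies $q\le\delta^{-C}$ with $\|q\alpha_I\|_{\R/\Z}\le\delta^{-C}M^{-|I|}$ for all these $I$. Each $\theta(y_J)$ is a fixed integer combination of the $\alpha_I$ with $|I|\ge|J|$. Each $\beta$ is a fixed integer combination of the $y_J$ with $|J|=|\beta|$. Hence $H_M(\theta)\lesssim\delta^{-C}$. We conclude that $\|A\|\lesssim H_M(\theta)^{-\kappa_0}$ for some $\kappa_0>0$.

For general $c$ with $\|c\|_M=1$, split $c$ at the level $\Lambda=H_M(\theta)^{\kappa_0/t}$. The two parts contribute $O(\Lambda H_M(\theta)^{-\kappa_0})$ and $O(\Lambda^{1-t})$. The lemma follows with $\kappa=\kappa_0(1-1/t)$.
\end{proof}

The second lemma removes a rational central character.

\begin{lemma}\label{l.periodic}
Let $\ell\ge2$, and let $\theta$ be a character of $L_\ell$ of order $q$. There is a finite dimensional representation $\rho_\theta$ with central character $\theta$ such that $n\mapsto\rho_\theta(g(n))$ has period $q\,(sD)!$. Every $\pi$ with central character $\theta$ is a subrepresentation of $\rho_\theta\otimes\pi'$ for some $\pi'$ of step $\ell-1$.
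\end{lemma}

\begin{proof}
Use the Magnus homomorphism $y_j\mapsto1+Y_j$ into the free associative ring on $Y_1,\dots,Y_D$, truncated above degree $\ell$. It kills $\Gamma_{\ell+1}$. It identifies $L_\ell$ with the Lie elements of degree $\ell$, which form a direct summand of the part of degree $\ell$; see \cite{Re}.

Reduce the coefficients modulo $q$. The image of $\Gamma$ is a finite group, in which the image of $\Gamma_\ell$ is central and isomorphic to $L_\ell/qL_\ell$. Let $\rho_\theta$ be induced from the character $\e(\theta)$ of this central subgroup. The coefficients of the image of $g(n)$ are integer valued polynomials in $n$ of degree at most $sD$. Modulo $q$, they have period $q\,(sD)!$.

Finally, $\pi'=\overline{\rho_\theta}\otimes\pi$ is trivial on $\Gamma_\ell$. Since $\rho_\theta\otimes\overline{\rho_\theta}$ contains the trivial representation, $\rho_\theta\otimes\pi'$ contains $\pi$.
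\end{proof}

The third lemma allows a small change of the central character.

\begin{lemma}\label{l.vector}
Let $M\ge1$, and let $\eta:L_\ell\to\R$ be a homomorphism with $M^{|\beta|}|\eta(\beta)|\le1$ for all $\beta$. There are a representation $\tau$ with central character $\eta\bmod1$ and a unit vector $\xi$ such that
\[
\|\tau(g(n))\xi-\xi\|\lesssim|n|/M,\qquad |n|\le M .
\]
\end{lemma}

\begin{proof}
Embed $\Gamma/\Gamma_{\ell+1}$ in the real free nilpotent Lie group $\mathsf G$ of step $\ell$. Let $Z=L_\ell\otimes\R$ be the last term of the lower central series of $\mathsf G$. The dilation $\delta_\lambda$ is the automorphism with $\delta_\lambda y_j=y_j^{\lambda^j}$, and it multiplies $\beta$ by $\lambda^{|\beta|}$. So the linear functional $\eta'=\eta\circ\delta_M$ on $Z$ has norm $O(1)$.

Let $V$ be a complement to $Z$ in the Lie algebra, so that each element of $\mathsf G$ is uniquely of the form $z\exp v$. Consider the functions on $\mathsf G$ with $\xi(zh)=\e(\eta'(z))\xi(h)$, normed in $L^2(V)$. Right translation $\mathsf R$ is a unitary representation on this space, and $Z$ acts by $\e(\eta')$. Take
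\[
\xi(z\exp v)=\e(\eta'(z))\chi(v),
\]
where $\chi$ is a fixed smooth compactly supported function of norm one. Multiplication in $\mathsf G$ is smooth and $\eta'=O(1)$. Hence $\|\mathsf R(h)\xi-\xi\|\lesssim\operatorname{dist}(h,1)$ for $h$ in any fixed compact set, the distance being Riemannian.

Put $\tau=\mathsf R\circ\delta_{1/M}$, which has the required central character. The element $\delta_{1/M}g(n)$ is the product of the $y_j$ raised to the powers $\binom njM^{-j}$. For $|n|\le M$, these powers are $O(|n|/M)$.
\end{proof}

\section{Proof of Proposition~\ref{p.compare}}

Lemma~\ref{l.periodic} produces periodic matrix factors, so the induction has to carry them along. Let $\rho$ be a sequence of unitary matrices with period $Q$, and let $0<a\le\frac12$. Call the pair $(\rho,Q)$ \emph{$(\ell,a)$-small} if
\begin{equation}\label{e.small}
\Bigl\|M^{-1}\sum_{|n|\le M}c(n)\,\rho(n)\otimes\pi(g(n))\Bigr\|\le a^{-1}Q^{-a}\|c\|_M
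\end{equation}
for all $\pi$ of step $\ell$, all $M\ge Q^{1/a}$ and all $c$. This is a condition on one scale at a time. The next lemma sums over the scales.

\begin{lemma}\label{l.induct}
For each $1\le\ell\le s$ and each $a$ there is $b>0$ with the following property. If $(\rho,Q)$ is $(\ell,a)$-small, $\pi$ has step $\ell$, and $Q^{1/a}\le M<N$, then
\begin{equation}\label{e.induct}
\Bigl\|\sum_{M<|n|\le N}w(n)\,\rho(n)\otimes\pi(g(n))\Bigr\|\lesssim_aQ^{-b}\,\mathfrak B_b(w).
\end{equation}
If $\ell\ge2$ and $\pi$ has central character $\theta$, the right side can be multiplied by $H_M(\theta)^{-b}$.
\end{lemma}

\begin{proof}
We induct on $\ell$. Note that the assertion becomes weaker as $b$ decreases. Write $\mathfrak m=\mathfrak m(w)$.

\emph{The case $\ell=1$.} By the spectral theorem we may assume that $\pi(g(n))=\e(P(n))$. The sum in \eqref{e.induct} is then $Q^{-1}\sum_{r\bmod Q}c_r\rho(r)$, where
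\[
c_r=Q\sum_{\substack{M<|n|\le N\\ n\equiv r\ (Q)}}w(n)\e(P(n)).
\]
Apply \eqref{e.small} to the trivial representation and the periodic sequence $c_r$, and let the scale there tend to infinity. We find that the sum has norm $O(Q^{-a}\mathfrak c_Q(w))$. So we can take $b=a/2$.

\emph{The case $\ell\ge2$.} We may assume that $\pi$ has a central character $\theta$. By the $j$th \emph{shell} we mean the set of $n$ with $M<|n|\le N$ and $2^{j-1}<|n|\le2^j$. For $R\in\{1,2,4,\dots\}$, let $\mathcal J_R$ be the set of $j$ for which this shell is nonempty and
\[
R\le H_{2^j}(\theta)<2R .
\]
The height is monotone, so $\mathcal J_R$ is an interval of integers. It is empty unless $2R>H_M(\theta)$. It therefore suffices to prove that the shells with $j\in\mathcal J_R$ together contribute
\begin{equation}\label{e.goal}
O\bigl((QR)^{-b}\,\mathfrak B_b(w)\bigr).
\end{equation}

There are two bounds for a single shell. The first is $O(Q^{-a}\mathfrak m)$, from \eqref{e.small}. For the second, split $n$ into the $Q$ residue classes on which $\rho$ is constant, and apply Lemma~\ref{l.decay}. This gives $O(QR^{-\kappa}\mathfrak m)$. Now
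\begin{equation}\label{e.min}
\min(Q^{-a},QR^{-\kappa})\le(QR)^{-a_1}
\end{equation}
for some $a_1=a_1(a,\kappa)>0$, as one sees by comparing $R$ with $Q^{2/\kappa}$. So each shell contributes $O((QR)^{-a_1}\mathfrak m)$.

Let $j^*=\max\mathcal J_R$, and let $L=C_1\log_2(2QR)$, where $C_1\ge3$ will be chosen below in terms of $a$. The shells with $j\le L$ or $j>j^*-L$ contribute $O(L(QR)^{-a_1}\mathfrak m)$, which is acceptable. We may assume that some shells remain. Their union has the form $M'<|n|\le N'$, with
\[
M'\ge2^{L-1},\qquad N'\le2^{j^*-L}.
\]

Since $H_{2^{j^*}}(\theta)<2R$, we can write $\theta=\theta_0+\eta$, where $\theta_0$ has some order $q_0<2R$ and $\eta$ is real valued, with
\[
q_0|\eta(\beta)|\le2R\,2^{-j^*|\beta|}\qquad\text{for all }\beta .
\]
For a remaining index $j$, this gives
\[
R\le H_{2^j}(\theta)\le\max(q_0,\,2R\,2^{-L}).
\]
It follows that
\begin{equation}\label{e.q0}
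R\le q_0<2R .
\end{equation}

Apply Lemma~\ref{l.vector} to $-\eta$ at the scale $M_0=2^{j^*}/(2R)\ge N'$, obtaining $\tau$ and $\xi$. Consider the operator
\[
\sum_{M'<|n|\le N'}w(n)\,\rho(n)\otimes\pi(g(n))\otimes\tau(g(n)).
\]
Its compression to the vectors of the form $v\otimes\xi$ is the sum we wish to bound, with the extra scalar factor $\langle\tau(g(n))\xi,\xi\rangle$ in the $n$th term. Removing that factor costs at most a constant times
\[
\sum_{|n|\le N'}|w(n)|\frac{|n|}{M_0}\lesssim\frac{N'}{M_0}\,\mathfrak m\le2R\,2^{-L}\mathfrak m\le\frac{\mathfrak m}{QR}.
\]
We may therefore replace $\pi$ by $\pi\otimes\tau$, whose central character is exactly $\theta_0$. By Lemma~\ref{l.periodic}, it then suffices to bound
\begin{equation}\label{e.new}
\sum_{M'<|n|\le N'}w(n)\,\rho'(n)\otimes\pi'(g(n)),\qquad \rho'(n)=\rho(n)\otimes\rho_{\theta_0}(g(n)),
\end{equation}
for representations $\pi'$ of step $\ell-1$. The sequence $\rho'$ has period $Q'=Qq_0(sD)!$, and $Q'\simeq QR$ by \eqref{e.q0}.

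We claim that $(\rho',Q')$ is $(\ell-1,a')$-small, with $a'$ depending on $a$ but not on $C_1$. For every $\pi'$ of step $\ell-1$, the representation $\rho_{\theta_0}\otimes\pi'$ has step $\ell$ and central character $\theta_0$. Both single scale bounds apply to it. At scales larger than $\max(Q^{1/a},q_0^2)$, they combine with \eqref{e.order}, \eqref{e.q0} and \eqref{e.min} to give the factor
\[
O\bigl(\min(Q^{-a},Qq_0^{-\kappa})\bigr)=O\bigl((Q')^{-a_1}\bigr).
\]
The claim follows once $a'\le\min(a,a_1)$ is small enough to absorb the implied constant.

Finally, choose $C_1$ so large that $2^{L-1}\ge(Q')^{1/a'}$. The induction hypothesis bounds \eqref{e.new} by $O((Q')^{-b'}\mathfrak B_{b'}(w))$ for some $b'>0$. This proves \eqref{e.goal}, with $b=\min(b',a_1/2,1)$.
\end{proof}

The pair $\rho\equiv1$, $Q=1$ is $(\ell,\frac13)$-small for every $\ell$. Let $b$ be the least of the corresponding exponents in Lemma~\ref{l.induct}. The terms $n=\pm1$ contribute $O(\mathfrak m(w))$. So the case $\ell=s$ proves the inequality in Proposition~\ref{p.compare}.

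For the convergence assertion, we show by induction on $\ell$ that the sums $\sum_{|n|\le N}w(n)\pi(g(n))$ converge strongly for every $\pi$ of step $\ell$. These sums are bounded uniformly in $N$ and $\pi$. By dominated convergence in a direct integral, we may assume that $\pi$ has a central character $\theta$. For $\ell=1$, convergence is the hypothesis. Let $\ell\ge2$.

If $\theta$ has infinite order, then $H_M(\theta)\to\infty$. The last part of Lemma~\ref{l.induct} shows that the series converges in norm.

If $\theta$ has finite order, then $\pi\subset\rho_\theta\otimes\pi'$ with $\pi'$ of step $\ell-1$. The periodic sequence $\rho_\theta(g(n))$ is a finite sum of constant matrices times characters $\e(rn/Q)$. Multiplying $\pi'(g(n))$ by such a character amounts to multiplying $\pi'(y_1)$ by $\e(r/Q)$, which gives another representation of step $\ell-1$. The induction hypothesis applies. This completes the proof of Proposition~\ref{p.compare}, and hence of Theorem~\ref{t.radon}.

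\section{Proof of Proposition~\ref{p.scalar}}

Extend $f$ to $\R$ by $f(y)=f(\lfloor y\rfloor)$, and identify a set of integers with the corresponding union of unit intervals. Let $\mathcal Mf$ be the uncentered Hardy--Littlewood maximal function of $|f|^t$, raised to the power $1/t$. Then $\mathfrak m(w_{\lfloor x\rfloor})\lesssim\mathcal Mf(x)$.

Fix $Q$, and let $\mathsf X=L^t(\Z/Q\Z)$ with normalized measure. This is a UMD space, with constants independent of $Q$ \cite{HNVW}. Define $F_P:\R\to\mathsf X$ by
\[
F_P(y)=Q\,f(y)\,\e(P(\lfloor y\rfloor))\,\mathbf 1_{\{\lfloor y\rfloor\bmod Q\}} .
\]
For integers $x$, the quantity $\mathfrak c_Q(w_x)$ is the supremum of
\[
\Bigl\|\sum_{M<|n|\le N}F_P(x+n)/n\Bigr\|_{\mathsf X}
\]
over $P$ and $Q\le M<N$. H\"older's inequality on each residue class shows that
\begin{equation}\label{e.holder}
\Bigl\|\frac1{|I|}\int_I\psi\,F_P\Bigr\|_{\mathsf X}\lesssim\inf_I\mathcal Mf
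\qquad\text{if }|\psi|\le1\text{ and }|I|\ge Q/2 .
\end{equation}
For a sequence in $\mathsf X$, let $\mathcal V$ denote its diameter if $Q>1$, and its $3$-variation if $Q=1$. In both cases $\mathcal V$ is subadditive under concatenation, and it is at most the sum of the norms of the increments.

\subsection*{The dyadic model}
For an interval $I$ with halves $I_\pm$, put
\[
h_I=\mathbf 1_{I_+}-\mathbf 1_{I_-},\qquad \tilde h_I=h_{I_+}-h_{I_-}.
\]
The function $\gamma(u)=\int h_{[0,1)}(v+u)\tilde h_{[0,1)}(v)\,dv$ is odd, Lipschitz, and supported in $[-1,1]$. A direct computation gives $\int_0^1\gamma=-\frac18$. Define
\begin{equation}\label{e.phi}
\varphi(u)=1+8\int_0^{|u|}\gamma .
\end{equation}
Then
\[
\frac{\varphi(2^{-j-1}u)-\varphi(2^{-j}u)}{u}=-8\int_{2^j}^{2^{j+1}}\frac{\gamma(u/L)}{L}\,\frac{dL}L .
\]
Write
\[
a(I,P)=|I|^{-1}\int_IF_P,\qquad c(I,P)=|I|^{-1}\int_IF_P\,h_I .
\]
Let $I$ be the interval containing $x$ in a uniformly translated grid of mesh $L$. The expectation of $c(I,P)\tilde h_I(x)$ is
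\[
\int F_P(y)\,L^{-1}\gamma((y-x)/L)\,dy .
\]
Replacing $y-x$ by $\lfloor y\rfloor-\lfloor x\rfloor$ in this integral costs $O(L^{-1}\mathcal Mf(x))$ when $L\ge Q$, by \eqref{e.holder}. These errors are summable over dyadic scales. Again by \eqref{e.holder}, the sharp truncations in $\mathfrak c_Q$ differ from the truncations by $\varphi(2^{-j}\cdot)$ at the next dyadic scales by $O(\mathcal Mf(x))$.

Restrict attention to $j_0\le j<j_1$, where $2^{j_0}$ is the least power of two which is at least $Q$. We will let $j_1\to\infty$ by monotone convergence. Take a dyadic grid with lengths $\varrho2^j$, uniformly translated, where $\varrho\in[1,2)$ is distributed according to $d\varrho/\varrho$. For $x\in\R$, let
\[
I_0\supset I_1\supset\dots\supset I_\nu
\]
be the grid intervals containing $x$, with lengths from $\varrho2^{j_1-1}$ down to $\varrho2^{j_0-1}$. Put
\[
W_Qf(x)=\sup_P\mathcal V\Bigl(\sum_{n<l}c(I_n,P)\tilde h_{I_n}(x):0\le l\le\nu\Bigr).
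\]
We have shown that $\mathfrak c_Q(w_{\lfloor x\rfloor})$ is at most a constant times $\mathcal Mf(x)$ plus the average of $W_Qf(x)$ over grids. For $Q=1$, the same holds for the supremum in \eqref{e.var}. The estimate we need is the following.

\begin{lemma}\label{l.model}
Let $|f|\le\mathbf 1_E$ with $E$ finite, let $0<\lambda\le1$, and put $G=\{\mathcal Mf\le\lambda\}$. There is a constant $C$, independent of $m$, such that for all large $m$ and every grid,
\[
\int_G(W_Qf)^m\lesssim_m\lambda^m(Q/\lambda)^{C}|E| .
\]
\end{lemma}

Assume the lemma. The case $Q=\lambda=1$, together with the maximal theorem, gives \eqref{e.var}. For \eqref{e.max}, bound the supremum over $Q$ by an $\ell^m$ sum. For large $m$ the series $\sum_QQ^{C-bm}$ converges, and $|\R\setminus G|\lesssim\lambda^{-t}|E|$. So there is a constant $C'$ such that, for all $u\ge\lambda$,
\[
|\{x:\mathfrak B_b(w_x)>C'u\}|\lesssim|\R\setminus G|+u^{-m}\lambda^{m-C}|E| .
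\]
Fix $p_1>t$. For $u\le1$ take $\lambda=u^{p_1/t}$. For $u>1$ take $\lambda=1$, so that $G=\R$. In both cases the right side is $O(u^{-p_1}|E|)$ once $m$ is large. This is a restricted weak type estimate for every $p_1>t$, and Marcinkiewicz interpolation gives \eqref{e.max}. It remains to prove Lemma~\ref{l.model}.

\subsection*{Selection and counting}
Write $P\sim_{I,K}P'$ if $P-P'=A+S$, where $A$ and $S$ are polynomials of degree at most $D$ such that
\begin{itemize}
\item $A$ has coefficients in $q^{-1}\Z$ for some $q\le K$;
\item $|S'|\le K/|I|$ at all points within distance $1$ of $I$.
\end{itemize}
Expand $P-P'$ about an integer near $I$ and apply Weyl's Inequality. We find $\kappa_1>0$ such that, for $|I|\ge\frac12$,
\begin{equation}\label{e.far}
P\not\sim_{I,K}P'\quad\Longrightarrow\quad\Bigl|\frac1{|I|}\int_I\e\bigl((P-P')(\lfloor y\rfloor)\bigr)\,dy\Bigr|\lesssim K^{-\kappa_1}.
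\end{equation}
The fractional endpoints of $I$ are harmless, because all polynomials are related when $|I|$ is less than a small power of $K$.

Let $\mathcal D$ be the collection of grid intervals which meet $G$ and have length between $\varrho2^{j_0-1}$ and $\varrho2^{j_1-1}$. By \eqref{e.holder}, there is $\sigma_0\simeq\lambda$ such that $\|a(I,P)\|\le\sigma_0$ for all $I\in\mathcal D$ and all $P$. For $i\ge1$, set
\[
\sigma_i=2^{-i}\sigma_0,\qquad K_i=(C_0\,2^iQ/\lambda)^{C_0},
\]
where $C_0$ is a large constant. In particular, $K_i\ge\max(2,Q/\sigma_i)$.

For each $i\ge1$ we select a collection $\mathcal P_i$ of pairs $(I,P)$, which we call \emph{tops}. Go through $\mathcal D$ in order of decreasing length. At the interval $I$, continue to select pairs $(I,P)$ for as long as both of these conditions can be met:
\begin{itemize}
\item $\|a(I,P)\|>\sigma_i$;
\item no top $(I',P')$ selected so far has $I'\supset I$ and $P\sim_{I,K_i}P'$.
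\end{itemize}
The next lemma applies at every stage of the process, and so shows that it terminates.

\begin{lemma}\label{l.count}
We have $\sum_{(I,P)\in\mathcal P_i}|I|\le4Q\sigma_i^{-2}|E|$.
\end{lemma}

\begin{proof}
The \emph{generation} of a top $(I,P)$ is the number of tops $(I',P')$ with $I'\supset I$ that were selected no later than $(I,P)$. Tops of the same generation have disjoint intervals. Let $\Omega_l$ be the union of the intervals of generation $l$, and let $\Omega_0=\R$. These sets decrease. Put $\Lambda=\lceil4Q\sigma_i^{-2}\rceil$.

Consider the tops with generation in $(l,l+\Lambda]$, and the associated functions $|I|^{-1/2}\mathbf 1_I\,\e(-P(\lfloor\cdot\rfloor))$. By \eqref{e.far}, distinct tops with $I'\subset I$ give functions with inner product $O(K_i^{-\kappa_1}(|I'|/|I|)^{1/2})$. Schur's test with the weights $|I|^{1/2}$ bounds the Gram matrix by $1+O(\Lambda K_i^{-\kappa_1})$. This is at most $2$ if $C_0$ is large.

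The norm of $\mathsf X$ is dominated by that of $L^2(\Z/Q\Z)$, and $F_P(y)$ has squared norm $Q|f(y)|^2$ in the latter space. Bessel's inequality therefore gives
\[
\sum_{l<l'\le l+\Lambda}|\Omega_{l'}|\le2Q\sigma_i^{-2}|E\cap\Omega_l| .
\]
In particular, $|\Omega_{l+\Lambda}|\le\frac12|E\cap\Omega_l|$. Sum the last display over $l=0,\Lambda,2\Lambda,\dots$.
\end{proof}

\subsection*{Trees}
Let $(I',P')\in\mathcal P_i$, and let $P''=P'+A$, where $A$ has coefficients in $q^{-1}\Z$ for some $q\le2K_i$. For each top there are $O(K_i^{D+2})$ possible functions $F_{P''}$.

The \emph{tree} $\mathbf T$ attached to these data is the set of grid intervals $J\subset I'$, of length at least $\varrho2^{j_0}$, with this property: whenever $J\subset J'\subset I'$, both halves of $J'$ satisfy $\|a(\cdot,P'')\|\le3\sigma_{i-1}$. Let $Y_{\mathbf T}(x)$ be the result of applying $\mathcal V$ to the partial sums, ordered by scale, of
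\[
\sum_{J\in\mathbf T}c(J,P'')\tilde h_J(x).
\]
We claim that
\begin{equation}\label{e.tree}
\|Y_{\mathbf T}\|_m\lesssim_m\sigma_i|I'|^{1/m}.
\end{equation}
Indeed, the sum $\sum_{J\in\mathbf T}c(J,P'')h_J$ is a stopped martingale minus its initial value, so it is bounded by $6\sigma_{i-1}$. We have $|\tilde h_J|=|h_J|$, and both families are martingale differences. Inserting random signs and using the UMD property, we see that replacing $h_J$ by $\tilde h_J$ changes the norm in $L^m(\R;\mathsf X)$ by at most a constant factor. Doob's inequality, or L\'epingle's inequality \cite{Lep} when $Q=1$, now gives \eqref{e.tree}.

\subsection*{Proof of Lemma~\ref{l.model}}
Fix $x\in G$ and $P$. The intervals $I_0,\dots,I_\nu$ containing $x$ all belong to $\mathcal D$. Say that $I_n$ is \emph{covered at level $i$} if some $(I',P')\in\mathcal P_i$ has $I'\supset I_n$ and $P\sim_{I_n,2K_i}P'$.

Let $n_i$ be the least $n$ for which $I_n$ is covered at one of the levels $1,\dots,i$. Put $n_i=\nu+1$ if there is no such $n$, and put $n_0=\nu+1$. The sequence $n_i$ is nonincreasing. By the selection rule,
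\[
\|a(I_n,P)\|\le\sigma_i\qquad\text{for }n<n_i .
\]
Moreover, $\|c(I_n,P)\|=\|a(I_{n+1},P)-a(I_n,P)\|$.

Divide the terms of $W_Qf(x)$ into groups, the $i$th group consisting of those $n$ with
\[
n_i\le n+1<n_{i-1}.
\]
Each term of the $i$th group has norm at most $2\sigma_{i-1}$, and a term that lies in no group vanishes.

Suppose that the $i$th group is nonempty. Then $I_{n_i}$ is covered at level $i$ by some top $(I',P')$. So $P=P''+S$, where $P''=P'+A$ is as in the definition of a tree $\mathbf T$, and $|S'|\le2K_i/|I_{n_i}|$ within distance $1$ of $I_{n_i}$. Put $L_i=\lceil2\log_2K_i\rceil$. The terms of the group with $n<n_i+L_i$ contribute $O(L_i\sigma_i)$. For each of the other terms,
\[
\bigl\|c(I_n,P)-\e(S(\lfloor x\rfloor))\,c(I_n,P'')\bigr\|\lesssim QK_i2^{n_i-n}.
\]
These errors sum to $O(Q/K_i)=O(\sigma_i)$.

We claim that $I_n\in\mathbf T$ for each of these other terms. It is enough to show that
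\begin{equation}\label{e.path}
\|a(J,P'')\|\le\sigma_{i-1}\qquad\text{whenever }I_{n+1}\subset J\subset I' ,
\end{equation}
because the average on the sibling of an interval is twice the average on the parent minus the average on the interval itself.

If \eqref{e.path} fails for some $J$, then $i\ge2$. By the selection rule, there is a top $(I^*,P^*)\in\mathcal P_{i-1}$ with $I^*\supset J$ and $P''\sim_{J,K_{i-1}}P^*$. Since $n\ge n_i+L_i$, we have $|S'|\le1/|I_{n+1}|$ within distance $1$ of $I_{n+1}$. Hence $P\sim_{I_{n+1},2K_{i-1}}P^*$, and $I_{n+1}$ is covered at level $i-1$. This contradicts $n+1<n_{i-1}$, and the claim follows.

So the $i$th group contributes at most $O(L_i\sigma_i)+Y_{\mathbf T}(x)$, and it is empty unless $x$ lies in the interval of a top in $\mathcal P_i$. Let $\mathcal E_i$ be the union of those intervals. We obtain the following bound on $G$, in which $P$ no longer appears:
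\[
W_Qf\lesssim\sum_{i\ge1}\Bigl[L_i\sigma_i\mathbf 1_{\mathcal E_i}+\Bigl(\sum_{\mathbf T\text{ of level }i}Y_{\mathbf T}^m\Bigr)^{1/m}\Bigr].
\]
By Lemma~\ref{l.count} and \eqref{e.tree}, the $i$th summand has $L^m$ norm at most a constant, depending on $m$, times
\[
L_i\sigma_i\bigl(K_i^{D+2}Q\sigma_i^{-2}|E|\bigr)^{1/m}\lesssim_m2^{-i}\lambda\,(2^iQ/\lambda)^{C/m}|E|^{1/m}.
\]
Here $C$ does not depend on $m$. For $m>C$ we can sum in $i$. This proves Lemma~\ref{l.model}, and with it Proposition~\ref{p.scalar}.

\section{Concluding Remarks}

Nilpotent groups cannot be replaced by solvable ones, even in Theorem~\ref{t.radon}. Let $S$ be the shift on $\ell^2(\Z)$. Let $A$ be multiplication by the sequence $a_n$ which equals $1$ for $n\ge0$ and $-1$ for $n<0$. The operators $U_1=AS^{-1}A$ and $U_2=S$ generate a metabelian group, and
\[
U_1^nU_2^n\delta_0=a_n\delta_0 .
\]
So the sums $\sum_{0<|n|\le N}U_1^nU_2^n/n$ have norm at least $\log N$.

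Our comparison of representations is a Hilbert space argument. It gives neither $\ell^p(G)$ bounds for $p\ne2$ in Theorem~\ref{t.radon}, nor pointwise convergence in the second system in Corollary~\ref{c.ww}. We expect the latter to hold.

\begin{conjecture}
Let $f\in L^\infty(X)$. For almost every $x$ the following is true. For all measure preserving transformations $S_1,\dots,S_k$ of a probability space $Y$ which generate a nilpotent group, all integer polynomials $P_i$, and all $h\in L^2(Y)$, the limit
\[
\lim_{N\to\infty}\sum_{0<|n|\le N}\frac{f(T^nx)}n\,h\bigl(S_1^{P_1(n)}\cdots S_k^{P_k(n)}y\bigr)
\]
exists for almost every $y$.
\end{conjecture}

For one transformation and $P_1(n)=n$, this is the theorem of \cite{DLTT}. A proof in general would seem to require a form of Lemma~\ref{l.induct} that is compatible with maximal functions on $Y$.

\end{document}
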